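# Optimal oblivious routing and the size of next-hop tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much memory optimal oblivious routing needs when every vertex must compute the flow of a route on its own edges, using its table and the addresses of the two terminals. For every fixed $\varepsilon>0$, the optimal competitive ratio $O(\log n)$ is achievable on all unit-capacity graphs with $n^{\varepsilon}$ bits per edge and per address. It is not achievable with $n^{o(1)}$ bits. On random cubic graphs we find the whole trade-off: with $S$ bits, $\log^4 n\le S\le n$, the best ratio is $\Theta(\log^2 n/\log S)$. This settles a question of Kelner and Maymounkov, who conjectured that linear tables are necessary.

**Keywords:** oblivious routing, compact routing, expanders, data structure lower bounds

## 1 Introduction

**Overview.** An oblivious routing scheme fixes the route between every two vertices before any traffic is known. Räcke [R08] showed that every undirected graph has such a scheme whose congestion is within $O(\log n)$ of optimal, and this factor is best possible [BL97, MMVW97]. To be usable, the scheme must also fit in the routers. Kelner and Maymounkov [KM09] showed that electrical flow is $O(\log n)$-competitive on bounded-degree expanders, and that it can be stored with about $n$ numbers per edge. They conjectured that, in their *next-hop model*, every $O(\log n)$-competitive scheme needs tables of size $\Omega(n)$. Later work obtained polylogarithmic tables, but only by giving up the optimal ratio [RS19, CR20].

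We show that tables of size $n^\varepsilon$ suffice for the optimal ratio, so the conjecture is false. We also show that its qualitative prediction is right: the tables must be polynomially large. To our knowledge, these are the first $O(\log n)$-competitive schemes for general graphs with tables of size $n^\varepsilon$, and the first lower bound showing that small tables force a worse ratio.

**Oblivious routing.** Throughout, $G=(V,E)$ is a connected simple graph with $n$ vertices and $m$ edges of unit capacity. Orient the edges arbitrarily. For a flow $f\in\mathbb R^E$, let $B^*f\in\mathbb R^V$ be its net outflow at each vertex. Let $\chi_v$ be the indicator vector of $v$.

An *oblivious routing scheme* is a family of flows $f_{st}$ with $B^*f_{st}=\chi_s-\chi_t$. A *demand set* assigns an amount $D(s,t)\ge0$ to each pair, and $\mathrm{opt}(D)$ is the least congestion of a multi-commodity flow routing it. The *competitive ratio* of the scheme is

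$$\eta=\sup_{D}\ \frac{\max_e\sum_{s,t}D(s,t)\,|f_{st}(e)|}{\mathrm{opt}(D)} .$$

The *expansion* of $G$ is $\min_X |E(X,V\setminus X)|/\min\{|X|,|V\setminus X|\}$.

**Representation.** In the next-hop model, a vertex $v$ must report the values of $f_{st}$ on its incident edges, for any $s$ and $t$, without consulting other vertices. Formally, a scheme has *size $S$* if there are

- an address $\mathrm{adr}_v$ of at most $S$ bits for each vertex, and
- a table $\mathrm{tab}_v$ of at most $S\deg(v)$ bits for each vertex,

such that a *decoder* $\Phi(\mathrm{adr}_s,\mathrm{adr}_t,\mathrm{tab}_v)$ outputs the values of $f_{st}$ at $v$. The decoder may depend on $n$ and $S$, but not on $G$.

The model of [KM09] is the special case in which addresses are given names in $[n]$ and decoding takes polylogarithmic time. Given names cannot work for all graphs: the middle vertex of a path would have to remember on which side each name lies, whatever the ratio. The question is therefore of interest for expanders, or when addresses may be chosen. We treat both cases.

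**Expanders.** Our first theorem is the lower bound. It allows chosen addresses, unlimited decoding time, and nonlinear schemes.

**Theorem 1.** *There is a constant $c>0$ with the following property. Let $\log n\le S\le n$, and fix any decoder. With probability $1-o(1)$ over a uniformly random cubic graph on $n$ vertices, every scheme of size $S$ has*

$$\eta\ \ge\ c\,\frac{\log^2 n}{\log S}.$$

The matching upper bound holds in the original model of [KM09].

**Theorem 2.** *Let $G$ have maximum degree $d_{\max}$ and expansion at least $\alpha\in(0,1]$, and let its vertices be numbered arbitrarily. For every integer $1\le k\le\log n$ there is a scheme with*

$$\eta=O(k\,d_{\max}\,\alpha^{-1}\log n)$$

*whose addresses are the vertex numbers, and whose tables have $O(n^{1/k}k\,\alpha^{-1}\log^2 n)$ bits per edge. Decoding takes $O(\log n)$ word operations per edge. The scheme can be built in randomized polynomial time.*

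Random cubic graphs have constant expansion. Taking $k=\lceil 8\log n/\log S\rceil$ gives tables of $O(S^{7/8})$ bits when $S\ge\log^4n$, and we obtain:

**Corollary 3.** *For $\log^4 n\le S\le n$, the best competitive ratio achievable with size $S$ on a random cubic graph is $\Theta(\log^2 n/\log S)$.*

Thus ratio $C\log n$, for a large constant $C$, costs exactly $n^{\Theta(1/C)}$ bits. Polylogarithmic tables cost a ratio of $\Theta(\log^2n/\log\log n)$.

**General graphs.** No expansion is needed to reach the optimal ratio with small tables.

**Theorem 4.** *For every graph $G$ and every integer $1\le k\le\log n$, there is a scheme of size $n^{1/k}\,\mathrm{polylog}\,n$ with $\eta=O(k^2\log n)$.*

By Theorems 1 and 4, ratio $O(\log n)$ is achievable on all graphs with size $n^\varepsilon$ for every fixed $\varepsilon>0$, and is not achievable with size $n^{o(1)}$. At the other end, Theorem 4 gives polylogarithmic size with ratio $O(\log^3n/(\log\log n)^2)$. This theorem is an existence statement, and its addresses may be polynomially long.

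**Analysis.** In a competitive scheme on an expander, the flow leaving a source must spread over polynomially many vertices. The heart of Theorem 1 is that, on a random graph, it takes $\Omega(\log n)$ steps to spread by a factor $\mathrm{poly}(S)$. Faster spreading would let the tables of a small sample of vertices predict many short paths, more than a random graph can contain. The flow must spread by this factor $\Omega(\log n/\log S)$ times, which gives the bound.

Theorem 2 shows that this is the only obstacle: it spreads the flow in $k$ stages along an embedded butterfly. For Theorem 4 we place such butterflies in the clusters of random partitions at all distance scales. The difficulty is that shortest paths inside a cluster may be badly congested. A fixed-point argument supplies edge lengths under which nearby vertices are joined by routes that are both short and well spread. Only $n^{O(1/k)}\mathrm{polylog}\,n$ of the resulting routings then have to be averaged.

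**Related work.** Oblivious routing began with Valiant and Brebner [VB81], and Räcke [R02, R08] extended it to all undirected graphs. Electrical schemes were studied in [KM09, LN09, FKPS24]. Combining [GHRSS24] with the localization bound of [GNS26] gives ratio $O(\log n)$ from mixtures of electrical flows. All of these schemes have large tables.

The closest work is on compact oblivious routing. Räcke and Schmid [RS19] obtain polylogarithmic tables for unit capacities, with a stated ratio of $O(\log^3n)$. Czerner and Räcke [CR20] allow capacities up to $W$, with ratio $O(\log^6n\log^3W)$. Both constructions run in polynomial time and let routers rewrite packet headers. Theorem 4 improves their ratios for unit capacities and needs no rewriting. Theorem 1 does not apply to schemes that rewrite headers. Trade-offs between table size and *stretch* are classical [PU89, TZ01].

We use several known ideas. Theorem 1 is a cell-sampling argument in the spirit of [SVY09, PTW10]. Embedding a hierarchical network in an expander appears in [GKS17, RS19], and Theorem 2 is a simple tuning of that idea. Theorem 4 follows Räcke's duality between congestion and length [R08]. It uses the partitions of [CKR04, FRT04, MN07], smoothed as in [LeN05] and in the $\ell_1$ routing of [RGHZL22]. Its exponential weights come from length-constrained expander decompositions [HRG22, HHT24].

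**Organization.** Section 2 collects preliminaries. Section 3 proves Theorem 1. Section 4 introduces the butterfly and proves Theorem 2. Section 5 proves Theorem 4. Section 6 has remarks and open problems. Two routine lemmas are proved in the appendices.

## 2 Preliminaries

Logarithms are base 2 unless written $\ln$, and $\tilde O$ hides a fixed power of $\log n$. We assume that $n$ is sufficiently large. We use the Chernoff bound in the following form: if $X$ is a sum of independent variables in $[0,W]$, then

$$\Pr[X\ge 6\,\mathbb EX+aW]\le 2^{-a}.\tag{1}$$

A *linear scheme* is a family of flows $(g_s)_{s\in V}$ with $B^*g_s=\chi_s-\sigma$, where $\sigma$ does not depend on $s$. It routes by $f_{st}=g_s-g_t$. Its *load* on an edge $e$ is

$$\mathrm{load}_g(e)=\sum_{uv\in E}|g_u(e)-g_v(e)|.$$

**Lemma 5** ([KM09]). *A linear scheme has $\eta\le\max_e\mathrm{load}_g(e)$.*

*Proof.* For any $s$–$t$ path, $|f_{st}(e)|$ is at most the sum of $|g_u(e)-g_v(e)|$ over the edges $uv$ of the path. Sum this over the paths of an optimal routing of $D$. Each edge $uv$ is counted with weight at most $\mathrm{opt}(D)$. ∎

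The next lemma is proved in Appendix A.

**Lemma 6.** *Let $G$ have expansion at least $\alpha$.*

*(a) If every vertex is an endpoint of total demand at most $1$, then $\mathrm{opt}(D)=O(\alpha^{-1}\log n)$.*

*(b) If $|A|\le|T|\le n/\log n$, and $D$ equals $1/|T|$ on $A\times T$ and $0$ elsewhere, then $\mathrm{opt}(D)=O(\alpha^{-1})$.*

In the *configuration model*, each vertex has three ports, and the $3n$ ports are paired uniformly at random. The resulting graph is simple with probability bounded away from zero, and conditioned on this it is a uniform cubic graph [B80]. A uniform cubic graph has expansion at least an absolute constant $\alpha_0>0$ with probability $1-o(1)$ [B88].

## 3 The cost of spreading a flow

In this section, set

$$r=\Big\lfloor\frac{\log n}{20}\Big\rfloor,\qquad N=\Big\lfloor\frac n{\log^4n}\Big\rfloor .$$

A ball of radius $r$ in a cubic graph has at most $3\cdot2^r$ vertices. We first show that short paths in a random graph cannot be predicted from a short description.

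**Lemma 7.** *Fix a family $\mathfrak F$ of at most $2^N$ relations $\mathcal R\subseteq V\times V$, each with at most $n^{5/4}$ pairs. With probability $1-o(1)$, a random cubic graph has the following property. For every $\mathcal R\in\mathfrak F$, the simple paths of length at most $r$ that join pairs of $\mathcal R$ cover at most $rN$ edges.*

*Proof.* It suffices to work in the configuration model. Fix $\mathcal R$. An *item* is a pair $(x,z)\in\mathcal R$ together with a sequence of at most $r$ port numbers. It is *realized* if following these ports from $x$ traces a simple path that ends at $z$. There are at most $M=n^{5/4}3^{r+1}$ items. Put them in a fixed order.

Suppose the realized items cover more than $rN$ edges. Scan them in order, and keep an item whenever it has an edge that no previously kept item has. Each kept item adds at most $r$ edges, so at least $N$ are kept. Hence some set of $N$ items is *good*: taken in order, each of its items is realized and has a new edge.

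Fix a set of $N$ items, and expose the pairing by following them in order. At most $rN$ edges are ever exposed, so each new edge picks its far port uniformly from at least $2n$ free ports.

Suppose the current item, with target $z$, is realized and has a new edge. Its last new edge must then land within distance $r$ of $z$ in the graph exposed before this item. That ball contains at most $9\cdot2^r$ ports, and the item exposes at most $r$ edges. The conditional probability of this event is therefore at most $q=9r2^r/(2n)$.

Since $6^r\le n^{0.13}$, a good set exists with probability at most

$$\binom MN q^N\le\Big(\frac{eMq}{N}\Big)^N\le n^{-N/2}.$$

A union bound over $\mathfrak F$ finishes the proof. ∎

### 3.1 Proof of the lower bound

*Proof of Theorem 1.* Assume that $G$ has expansion at least $\alpha_0$. Assume also that it satisfies Lemma 7 for a family $\mathfrak F$, specified in the last step, that depends only on $n$, $S$ and the decoder. Fix a scheme of size $S$ with ratio $\eta$.

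*Sparse demands:* Let $T$ be a fixed set of $\lceil\sqrt n\rceil$ vertices. For a source $s\notin T$, define its *usage* of a vertex $v$ by

$$u_s(v)=\frac1{|T|}\sum_{t\in T}\sum_{e\ni v}|f_{st}(e)| .$$

This number is determined by $\mathrm{adr}_s$, $\mathrm{tab}_v$ and the addresses of $T$.

By Lemma 6(b), $\sum_{s\in A}u_s(v)\le\kappa$ for every $v$ and every set $A$ of at most $|T|$ sources. Here $\kappa=C\eta\ge1$, with $C$ an absolute constant. Suppose, for a contradiction, that

$$\kappa\le10^{-6}\,\frac{\log^2n}{\log S}.\tag{2}$$

Put $\theta=n^{-1/10}$ and $U_s=\{v:u_s(v)\ge\theta\}$. Since $|T|\theta>\kappa$, a vertex $v$ lies in $U_s$ for fewer than $|T|$ sources. Therefore

$$\sum_{s:\ v\in U_s}u_s(v)\le\kappa\qquad\text{for every }v.\tag{3}$$

Call a source $s$ *typical* if $\sum_{v\in U_s}u_s(v)\le4\kappa$. Summing (3) over $v$ shows that at least $n/2$ sources are typical. A typical source has $|U_s|\le4\kappa/\theta\le n^{1/8}$.

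*Random paths:* For a typical $s$, choose $t\in T$ uniformly. Then choose a simple $s$–$t$ path $\Gamma_s$ from a decomposition of $f_{st}$ into paths and cycles, with probability equal to its weight. We have

$$\Pr[v\in\Gamma_s]\le u_s(v),\qquad u_s(s)\ge1 .$$

Since $|U_s|=o(|T|)$, the path ends outside $U_s$ with probability $1-o(1)$. Let $Z_s$ be the number of its vertices in $U_s$. Then $\mathbb EZ_s\le4\kappa$.

*Large tables:* The probability that $\Gamma_s$ visits a vertex outside $U_s$ within distance $r$ of $s$ is at most $3\cdot2^r\theta=o(1)$. Hence $Z_s\ge r$ with probability $1-o(1)$, and $4\kappa\ge r/2$. This contradicts (2) if $S>n^{1/2000}$. From now on, $S\le n^{1/2000}$.

*Levels:* Put $H=\log^4n$, $K=S^{25}$ and $\tau_i=K^{-i}$. Let $L$ be the largest integer with $\tau_{2L+1}\ge\theta$. Then

$$L\ge\frac{\log n}{1000\log S},\qquad 2L+1\le\log n,\qquad \frac{\tau_{2L}}H\ge\theta .$$

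For $0\le i\le2L$, let $x_i$ be the first vertex of $\Gamma_s$ with $u_s(x_i)<\tau_i$. These vertices exist whenever the path ends outside $U_s$, and none of them is $s$.

The predecessor of $x_i$ has usage at least $\tau_i$. At most $4\kappa/\tau_i$ vertices have such usage, and they have at most $12\kappa/\tau_i$ neighbors. The probability that the path visits one of these neighbors with usage below $\tau_i/H$ is at most $12\kappa/H$. By a union bound over $i$, with probability $1-o(1)$,

$$\tau_i/H\le u_s(x_i)<\tau_i\qquad\text{for all }0\le i\le2L.\tag{4}$$

Call $\Gamma_s$ *regular* if (4) holds and $Z_s\le16\kappa$. By Markov's inequality, this has probability at least $2/3$.

On a regular path the vertices $x_0,\dots,x_{2L}$ are distinct and appear in this order, and every vertex up to $x_{2L}$ lies in $U_s$. Consider the $L$ segments from $x_{i-1}$ to $x_{i+1}$, for odd $i$. Their total length is at most $16\kappa$. At least half of them therefore have length at most $32\kappa/L$, which is at most $r$ by (2).

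By averaging, we can fix an odd $i$ such that

$$\sum_{s\text{ typical}}\Pr\big[\Gamma_s\text{ is regular and its segment }x_{i-1}\to x_{i+1}\text{ has length}\le r\big]\ge\frac n6 .\tag{5}$$

*Records:* Each outcome counted in (5) gives a *record* $(s,x,y,z)=(s,x_{i-1},x_i,x_{i+1})$. The *mass* of a record is its probability. We call $y$ its *middle* and $\{s,x,z\}$ its *triple*.

By (3), the records with a given middle have total mass at most $\kappa$. Call $y$ *busy* if this mass is at least $1/12$. By (5), at least $n/(12\kappa)$ vertices are busy.

Fix a busy $y$ and any vertex $w$. Using (3) and (4), we bound the mass of the records with middle $y$ whose triple contains $w$.

- If $s=w$, the mass is at most $u_w(y)<\tau_i\le1/K$.
- If $x=w$, then $u_s(w)\ge\tau_{i-1}/H$. There are at most $\kappa H/\tau_{i-1}$ such sources, and each contributes at most $u_s(y)<\tau_i$. The total is at most $\kappa H/K$.
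- If $z=w$, we use $u_s(y)\ge\tau_i/H$. There are at most $\kappa H/\tau_i$ such sources, and each contributes at most $u_s(w)<\tau_{i+1}$. The total is again at most $\kappa H/K$.

So $w$ accounts for mass at most $3\kappa H/K$. Take a maximal family of records with middle $y$ and pairwise disjoint triples. Its vertices meet the triple of every record with middle $y$. Since $\kappa H\le\log^6n\le S^6$, the number of records in the family is at least

$$\frac{1/12}{9\kappa H/K}\ge\frac{S^{25}}{108\,S^6}\ge S^{18}.$$

*Sampling:* Form a set $A$ by including each vertex independently with probability $p=S^{-6}$. For a busy $y$, at least one of the $p^{-3}$ disjoint triples lies in $A$ with probability at least $1-1/e$. In that case we say that $y$ is *captured*. Also, $|A|\le2pn$ with probability $1-o(1)$. We can thus fix $A$ with $|A|\le2pn$ that captures at least half of the busy vertices, hence at least $n/(24\log^2n)$ vertices.

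*Encoding:* Let $\mathcal R$ consist of the pairs $(x,z)$ for which some $s\in A\setminus T$ satisfies

$$x,z\in U_s\cap A\qquad\text{and}\qquad|U_s\cap A|\le n^{1/8}.$$

Then $|\mathcal R|\le n^{5/4}$. Every captured vertex lies on a simple path of length at most $r$ that joins a pair of $\mathcal R$.

The decoder determines $\mathcal R$ from the addresses of $T$ together with the names, addresses and tables of the vertices in $A$. One vertex has at most $n2^{4S+2}\le2^{6S}$ possible such entries. The number of possible descriptions is therefore at most

$$2^{\,2S|T|+12pnS+1}\le2^N,$$

because $pnS\le n/\log^5n$ and $S|T|\le n^{0.51}$.

Let $\mathfrak F$ be the family of all relations with at most $n^{5/4}$ pairs that arise from such descriptions. It does not depend on $G$. By Lemma 7, at most $2rN<n/(24\log^2n)$ vertices are captured. This contradiction shows that (2) fails, which proves the theorem. ∎

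## 4 Butterflies

Let $b\ge2$ be a power of two. Let $x_0,\dots,x_{N-1}$ be a list of vertices, with repetitions allowed, whose length $N$ is a power of two. Put $h=\lceil\log_bN\rceil$.

For $0\le i\le h$, divide the positions $0,\dots,N-1$ into consecutive *blocks* of length $\min\{b^i,N\}$. A block $I$ of level $i<h$ lies in a unique block $I^+$ of level $i+1$. For each such $I$ and each $q\in I^+$, create a *link* from $p$ to $q$, where $p$ is the position in $I$ with $p\equiv q\pmod{|I|}$. The *weight* of this link is $|I|/|I^+|$, which lies in $[1/b,1]$.

Suppose that each link has been assigned a walk in $G$ from $x_p$ to $x_q$, viewed as a unit flow. Let $P_I$ be the average of the $|I^+|$ walks of $I$, and put

$$\phi_p=\sum_{I\ni p,\ \mathrm{level}(I)<h}P_I .$$

Let $\nu$ be the distribution of $x_p$ for a uniformly random position $p$.

**Lemma 8.** *(a) $B^*\phi_p=\chi_{x_p}-\nu$, and $\phi_p$ is a sum of $h$ averages of walks.*

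*(b) The links at a position have total weight at most $2h$, so there are at most $2bh$ of them.*

*(c) $\sum_p|\phi_p(e)|$ is at most the number of traversals of $e$ by the walks, each counted with the weight of its link.*

*(d) If $e$ is traversed $c$ times, then $p\mapsto\phi_p(e)$ is a step function with at most $2c+1$ steps. Its values are integer multiples of $1/N$.*

*Proof.* The tails of the links of $I$ are uniform on $I$, and their heads are uniform on $I^+$. The divergences therefore telescope, which gives (a). At each level, a position is the tail of $|I^+|/|I|$ links and the head of equally many, which gives (b). Part (c) follows from $\sum_p|\phi_p(e)|\le\sum_I|I|\,|P_I(e)|$. For (d), a traversal by a walk of $I$ adds $\pm1/|I^+|$ to the function on the interval $I$. ∎

*Proof of Theorem 2.* List the vertices by number, and pad the list to a power of two $N<2n$ by repeating an initial segment. Let $b$ be the least power of two with $b\ge N^{1/k}$. Then $h\le k$ and $b\le4n^{1/k}$.

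Regard each link as a demand equal to its weight. By Lemma 8(b), each vertex is an endpoint of total demand at most $4k$. By Lemma 6(a), these demands have a fractional routing with congestion $O(k\alpha^{-1}\log n)$, which linear programming finds. Give each link one simple path, drawn independently from this routing. By (1), with high probability every edge carries total weight $O(k\alpha^{-1}\log n)$.

Let $g_s=\phi_s$, where $s$ is identified with its first position in the list. This is a linear scheme by Lemma 8(a). By Lemma 8(c),

$$\mathrm{load}_g(e)\le d_{\max}\sum_s|g_s(e)|=O(k\,d_{\max}\,\alpha^{-1}\log n),$$

and Lemma 5 gives the ratio.

Each edge is traversed $O(bk\alpha^{-1}\log n)$ times. Its endpoints store the step function of Lemma 8(d), using $O(\log n)$ bits per step. Two binary searches return $g_s(e)-g_t(e)$. ∎

## 5 General graphs

In this section $b$ is a power of two with $2\le b\le n$, and $\bar k=1+\log_bn$. We first reduce Theorem 4 to finding, for any prices on the edges, a compact scheme that is cheap on average and not too congested anywhere.

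**Theorem 9.** *For every $\ell\in\mathbb R^E_{\ge0}$ there is a linear scheme $g$ such that:*

*(i) $\sum_e\ell_e\,\mathrm{load}_g(e)=O(\bar k^2\log n)\,\|\ell\|_1$;*

*(ii) $\mathrm{load}_g(e)=\tilde O(b^3)$ for every $e$;*

*(iii) a fixed decoder computes $g_s(e)$ from $\tilde O(1)$ bits attached to $s$ and $\tilde O(b^3)$ bits attached to $e$.*

*Proof of Theorem 4.* Only finitely many linear schemes on $G$ satisfy (ii) and (iii). By (i) and the minimax theorem, some distribution over them has expected load $O(\bar k^2\log n)$ on every edge.

Let $W=\tilde O(b^3)$ be the bound in (ii), and draw $M=\lceil3W\log n\rceil$ independent samples. By (1), with positive probability their average load is $O(\bar k^2\log n)$ on every edge. The average of the sampled schemes is a linear scheme, and its load is at most their average load. Concatenating their data gives addresses of $\tilde O(b^3)$ bits and tables of $\tilde O(b^6)$ bits per edge.

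Take $b$ to be the largest power of two not exceeding $\max\{2,n^{1/(6k)}\}$. Then $\bar k=O(k)$ and $b^6=O(n^{1/k})$. Lemma 5 completes the proof. ∎

It remains to prove Theorem 9. We may assume $\|\ell\|_1=m$. Define *scales* $\Delta_j=2^{j-1}$ for $0\le j\le J$, where $\Delta_J$ is the least power of two that is at least $32m$. Thus $J=O(\log n)$.

### 5.1 Lengths that spread traffic

For edge lengths $\lambda$, let $d$ be the shortest-path metric, and let $\mu(x)=\sum_{e\ni x}\lambda_e$.

**Lemma 10.** *There are integer lengths $\lambda_e\ge\max\{1,\ell_e\}$ with $\|\lambda\|_1\le4m$, and numbers $F_j(x,e)\in[0,1]$, such that*

$$\sum_j\sum_x\frac{\mu(x)}{\Delta_j}F_j(x,e)=O(\bar k\log n)\qquad\text{for every }e.\tag{6}$$

*Moreover, whenever $d(x,y)\le\Delta_j$, there is a random $x$–$y$ walk $\Gamma_j(x,y)$, made of two simple paths, with these properties:*

*(a) its expected $\lambda$-length is at most $8\bar k\Delta_j$;*

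*(b) its expected number of traversals of $e$ is at most $b^2\big(F_j(x,e)+F_j(y,e)\big)$.*

*Proof.* *Traffic:* Let $p$ range over the simplex $\{p\in\mathbb R^E_{\ge0}:\|p\|_1=m\}$. Put $\lambda'_e=\ell_e+1+p_e$, and let $d'$ and $\mu'$ be the associated metric and measure. Note that $\mu'(V)=6m$.

For $x\ne z$, let $\gamma(x,z)$ be a random simple $x$–$z$ path, chosen with probability proportional to $(2d'(x,z)-\text{its }\lambda'\text{-length})_+$. Let $\gamma(x,x)$ be the empty path. With $\delta_j=\Delta_j/\ln b$, define the distributions

$$\pi_{j,x}(z)=\frac{e^{-d'(x,z)/\delta_j}}{Z_{j,x}} .$$

Here $Z_{j,x}\ge1$, because of the term $z=x$. The entropy of $\pi_{j,x}$ equals $\mathbb E\,d'(x,z)/\delta_j+\ln Z_{j,x}$ and is at most $\ln n$. Hence

$$\mathbb E_{z\sim\pi_{j,x}}\,d'(x,z)\le\Delta_j\log_bn.\tag{7}$$

Let $F_j(x,e)$ be the probability that $e\in\gamma(x,z)$ when $z\sim\pi_{j,x}$. Define the *traffic* on $e$ as

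$$\xi_e(p)=\sum_{j,x}\frac{\mu'(x)}{\Delta_j}F_j(x,e).$$

It is continuous in $p$. The path $\gamma(x,z)$ has length at most $2d'(x,z)$, so (7) gives

$$\sum_ep_e\xi_e\le\sum_e\lambda'_e\xi_e\le Ym,\qquad\text{where }Y=12(J+1)\log_bn.\tag{8}$$

*Fixed point:* Let $\zeta_e=(\xi_e-Y)_+$. By Brouwer's theorem, the map $p\mapsto m(p+\zeta)/(m+\|\zeta\|_1)$ has a fixed point, and there $\|\zeta\|_1\,p=m\zeta$. If $\zeta\ne0$, then $p$ is supported on edges with $\xi_e>Y$, which contradicts (8). So $\xi_e\le Y$ for all $e$.

Fix this $p$ and put $\lambda_e=\lceil\lambda'_e\rceil$. Then $\lambda'\le\lambda\le2\lambda'$ and $\|\lambda\|_1\le4m$, and (6) follows.

*Walks:* Let $d(x,y)\le\Delta_j$. By the triangle inequality,

$$\pi_{j,x}(z)\le e^{2d'(x,y)/\delta_j}\,\pi_{j,y}(z)\le b^2\,\pi_{j,y}(z).$$

To form $\Gamma_j(x,y)$, draw $z\sim\pi_{j,x}$, follow $\gamma(x,z)$, and then follow $\gamma(y,z)$ backwards. The last inequality gives (b). The $\lambda$-length of the walk is at most $4\big(d'(x,z)+d'(y,z)\big)\le8d'(x,z)+4\Delta_j$, so (7) gives (a). ∎

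### 5.2 Hubs

Fix the lengths of Lemma 10, and write $\mathcal B(x,t)$ for the closed ball in $d$. Let $\Lambda$ be the least power of two that is at least $128\ln n$, and put $t_j=\Delta_j/\Lambda$. The next lemma provides smooth partitions at all scales. It is proved in Appendix B.

**Lemma 11.** *For some $R=O(\log n)$ and each level $0\le j\le J$, there is a family $\mathcal H_j$ of vertex sets, called hubs, consisting of the parts of $R$ partitions of $V$ (counted with multiplicity). Each hub $C\in\mathcal H_j$ has diameter at most $\Delta_j$ and carries a function $q_C:V\to[0,1]$, whose values are rationals with $O(\log n)$ bits. For $e=uv$, put $\omega_j(e)=\sum_{C\in\mathcal H_j}|q_C(u)-q_C(v)|$. Then:*

*(a) $\sum_{C\in\mathcal H_j}q_C=1$, and $q_C(x)>0$ implies $\mathcal B(x,t_j)\subseteq C$;*

*(b) $\omega_j(e)\le8\lambda_e/t_j$;*

*(c) $\sum_j\Delta_j\sum_e\omega_j(e)=O(m\log n)$;*

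*(d) hubs of level $0$ are singletons, and the functions of level $J$ are constant.*

We discard any hub whose function is identically zero.

### 5.3 Proof of Theorem 9

*Atoms:* An *atom* of level $j\ge1$ is a pair $a=(C,C')\in\mathcal H_{j-1}\times\mathcal H_j$ for which $Q_a=q_Cq_{C'}$ is not identically zero. Put

$$V_a=C\cap C',\qquad w_a=\sum_{uv\in E}|Q_a(u)-Q_a(v)| .$$

The $\ell_1$ distance between two product distributions is at most the sum of the distances between their factors. So, for $e=uv$,

$$\sum_{a\text{ of level }j}|Q_a(u)-Q_a(v)|\le\omega_{j-1}(e)+\omega_j(e)\le\frac{12\lambda_e}{t_{j-1}} .\tag{9}$$

Only edges that meet $V_a$ contribute to $w_a$. Hence $w_a\le12\mu(V_a)/t_{j-1}$.

We also have $\mu(V_a)\ge t_{j-1}$. Indeed, by Lemma 11(a), $V_a$ contains a ball $\mathcal B(x,t_{j-1})$. If $V_a\neq V$, a shortest path from $x$ to $V\setminus V_a$ is longer than $t_{j-1}$, and each of its edges meets $V_a$. If $V_a=V$, then $\mu(V_a)\ge2m>t_J$. Therefore $N_a=\lceil\mu(V_a)/t_{j-1}\rceil$ satisfies

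$$\frac{w_a}{12}\le N_a\le\frac{2\mu(V_a)}{t_{j-1}} .\tag{10}$$

*Tokens:* Give each atom $a$ exactly $N_a$ *tokens*. Place each token independently at a vertex $x\in V_a$, chosen with probability $\mu(x)/\mu(V_a)$. A vertex lies in $V_a$ for at most $R^2$ atoms of each level. By (10),

$$\mathbb E[\text{number of level-}j\text{ tokens at }x]\le\frac{2R^2\mu(x)}{t_{j-1}} .\tag{11}$$

For each hub $C$, list the tokens of all atoms that have $C$ as a component, keeping the tokens of each atom consecutive. Pad the list to a power of two by repeating an initial segment. By (10), the list has length $\mathrm{poly}(n)$, and all of its tokens lie in $C$.

Build the butterfly of Section 4 on this list. It has at most $h=O(\bar k)$ stages. If $C\in\mathcal H_j$, give each link an independent sample of $\Gamma_j$ between its ends. Let $\phi^C_p$ and $\nu_C$ be the resulting flows and distribution, where a token $p$ is identified with its first position in the list.

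*The scheme:* For $a=(C,C')$ and $s\in V$, define

$$P_a=\frac1{N_a}\sum_{p\text{ a token of }a}\big(\phi^{C'}_p-\phi^C_p\big),\qquad g_s=\sum_aQ_a(s)P_a .$$

By Lemma 8(a), $B^*P_a=\nu_C-\nu_{C'}$. Put $\sigma_j(s)=\sum_{C\in\mathcal H_j}q_C(s)\nu_C$. The atoms of level $j$ contribute $\sigma_{j-1}(s)-\sigma_j(s)$ to $B^*g_s$. By Lemma 11(d), $\sigma_0(s)=\chi_s$, and $\sigma_J(s)$ does not depend on $s$. So $g$ is a linear scheme, and

$$\mathrm{load}_g(e)\le\sum_aw_a|P_a(e)| .\tag{12}$$

*Average load:* For an atom of level $j$, Lemmas 8(a) and 10(a) give $\mathbb E\sum_e\lambda_e|P_a(e)|=O(\bar k^2\Delta_j)$. Using $\ell\le\lambda$, then (12), (9) and Lemma 11(c),

$$\mathbb E\sum_e\ell_e\,\mathrm{load}_g(e)\le O(\bar k^2)\sum_{j\ge1}\Delta_j\sum_e\big(\omega_{j-1}(e)+\omega_j(e)\big)=O(\bar k^2m\log n).$$

By Markov's inequality, (i) holds with probability at least $1/2$.

*Traversals:* Let $c(e)$ be the number of traversals of $e$ by the walks of all hubs. Write $j(p)$ for the level of token $p$ and $x_p$ for its location, and put

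$$X_e=\sum_p\big(F_{j(p)-1}(x_p,e)+F_{j(p)}(x_p,e)\big).$$

This is a sum of independent variables in $[0,2]$. By (11) and (6), its mean is $O(R^2\Lambda\bar k\log n)=\tilde O(1)$. By (1), with high probability $X_e=\tilde O(1)$ for all $e$.

Condition on such token locations. A token occupies at most two positions in each of its two hubs, and each position meets at most $2bh$ links. Lemma 10(b) then bounds the conditional mean of $c(e)$ by $4b^3hX_e$. The walks are conditionally independent, and each traverses $e$ at most twice. By (1) again, with high probability $c(e)=\tilde O(b^3)$ for all $e$. Fix an outcome in which this bound and (i) both hold.

*Maximum load:* By (12), (10) and Lemma 8(c),

$$\mathrm{load}_g(e)\le12\sum_C\sum_p|\phi^C_p(e)|\le12\,c(e).$$

This is (ii).

*Representation:* For each traversal of $e$, the edge stores the hub, the block $I$, the length $|I^+|$, and the direction. This takes $O(c(e)\log n)$ bits and determines every $\phi^C_p(e)$.

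A vertex $s$ has $Q_a(s)>0$ for at most $R^2J$ atoms. For each of them it stores $Q_a(s)$, the identifiers of the two hubs, and the interval that the atom occupies in each of the two lists. This takes $\tilde O(1)$ bits. Together these data determine $g_s(e)$, which is (iii). ∎

## 6 Conclusions

In the next-hop model, the memory needed for $O(\log n)$-competitive routing is polynomial, with an arbitrarily small exponent. On random cubic graphs the trade-off is now known up to a constant factor in the ratio.

Packets can follow our routes without any change to their headers. At a vertex other than $t$, a packet leaves along an edge with probability proportional to the outgoing flow. The outflows form a supersolution of the equations for the expected numbers of visits, so the packet traverses $e$ at most $|f_{st}(e)|$ times in expectation. The long addresses of Theorem 4 need not travel with the packet. We bounded the average load of the $M$ sampled schemes, so the sender may pick one of them at random and put only the corresponding $\tilde O(1)$ bits in the header.

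Three questions remain open.

1. For general graphs and size $n^{1/k}$, our bounds are $\Omega(k\log n)$ and $O(k^2\log n)$. They differ when $k$ grows. We expect the lower bound to be the truth.
2. Can Theorem 4 be achieved with polylogarithmic addresses and polynomial preprocessing time, or extended to arbitrary capacities?
3. The proof of Theorem 1 uses that a vertex can tell how much of a route passes through it. Does the bound still hold when a vertex only has to forward the packets that reach it, and may rewrite their headers?

## Appendix A. Proof of Lemma 6

Leighton and Rao [LR99] show that all pairs of vertices can simultaneously exchange

$$\Omega\Big(\frac1{\log n}\Big)\cdot\min_X\frac{|E(X,V\setminus X)|}{|X|\,|V\setminus X|}$$

units of flow with congestion $1$. The minimum is at least $\alpha/n$. So the *uniform* demand set, with $1/n$ between each ordered pair, has congestion $O(\alpha^{-1}\log n)$.

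For (a), split every demand equally among the $n$ possible intermediate vertices. The resulting demands are at most twice the uniform ones.

For (b), let $w:V\to[0,1]$ have total $|A|$. The vector $w-(|A|/n)\mathbf 1$ has entries in $[-1,1]$ and sum zero. Its sum over any $X$ is therefore at most $\min\{|X|,|V\setminus X|\}$ in absolute value. By the max-flow min-cut theorem, it can be routed with congestion $1/\alpha$. A path decomposition sends the weight $w(v)$ of each vertex $v$ to some distribution over $V$, in such a way that the total arriving is uniform.

Apply this once to $w=\mathbf 1_A$ and once to $w=(|A|/|T|)\mathbf 1_T$. Route each demand $(s,t)$ from $s$ to a point drawn from the distribution of $s$, then to an independent point drawn from the distribution of $t$, and finally to $t$. The middle legs together form $|A|/n\le1/\log n$ times the uniform demand set. All three legs thus have congestion $O(1/\alpha)$. ∎

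## Appendix B. Proof of Lemma 11

Mendel and Naor [MN07, Lemma 3.1] prove the following. For every finite metric space and every $\Delta>0$, there is a random partition $\mathcal P$ into sets of diameter at most $\Delta$ such that, for all $x$ and $0<t\le\Delta/8$,

$$\Pr[\mathcal B(x,t)\subseteq\mathcal P(x)]\ge\Big(\frac{|\mathcal B(x,\Delta/8)|}{|\mathcal B(x,\Delta)|}\Big)^{16t/\Delta}.$$

Here $\mathcal P(x)$ is the part containing $x$. Put $\rho_j(x)=\ln\big(|\mathcal B(x,\Delta_j)|/|\mathcal B(x,\Delta_j/8)|\big)$. At scale $\Delta_j$, for $t\le\Delta_j/8$, we get

$$\Pr[\mathcal B(x,t)\not\subseteq\mathcal P(x)]\le\frac{16\,t\,\rho_j(x)}{\Delta_j}.\tag{13}$$

By telescoping, $\sum_j\rho_j(x)\le3\ln n$.

*Construction:* At each level, draw $R$ independent partitions. For a part $C$ at level $j$, put

$$\psi_C(x)=\min\Big\{1,\ \Big(\frac{d(x,V\setminus C)}{t_j}-1\Big)_+\Big\},$$

with $d(x,\emptyset)=\infty$. This function is $(1/t_j)$-Lipschitz. It vanishes unless $\mathcal B(x,t_j)\subseteq C$, and it equals $1$ if $\mathcal B(x,2t_j)\subseteq C$.

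By (13), the ball $\mathcal B(x,2t_j)$ is cut with probability at most $32\ln n/\Lambda\le1/4$. For a suitable $R=O(\log n)$, Hoeffding's inequality shows that, with probability at least $3/4$,

$$\Psi_j(x):=\sum_{C\in\mathcal H_j}\psi_C(x)\ge R/2\qquad\text{for all }j\text{ and }x.\tag{14}$$

When (14) holds, set $q_C=\psi_C/\Psi_j$. This gives (a). Distances are integers and each $t_j$ is a power of two, so the values of $q_C$ have $O(\log n)$ bits.

Since $\Delta_0<1$, the hubs of level $0$ are singletons. Since $\Delta_J/8\ge\|\lambda\|_1$, we have $\rho_J=0$, and by (13) the partitions of level $J$ are trivial. This gives (d).

*Variation:* Nonzero nonnegative vectors $y,z$ satisfy $\big\|y/\|y\|_1-z/\|z\|_1\big\|_1\le2\|y-z\|_1/\|y\|_1$. So, under (14), for $e=uv$,

$$\omega_j(e)\le\frac4R\sum_{C\in\mathcal H_j}|\psi_C(u)-\psi_C(v)| .\tag{15}$$

One partition contributes at most $2\min\{1,\lambda_e/t_j\}$ to this sum, which gives (b).

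A partition contributes nothing unless it cuts $\mathcal B(u,2t_j+\lambda_e)$. Suppose $\lambda_e\le\Delta_j/24$. Then the radius of this ball is at most $3\max\{t_j,\lambda_e\}\le\Delta_j/8$. By (13), the expected contribution of one partition is at most

$$2\min\{1,\lambda_e/t_j\}\cdot\frac{48\max\{t_j,\lambda_e\}\,\rho_j(u)}{\Delta_j}=\frac{96\,\lambda_e\,\rho_j(u)}{\Delta_j}.$$

The remaining scales have $\Delta_j<24\lambda_e$, so they sum to at most $48\lambda_e$. At each of them a partition contributes at most $2$.

Multiply the right side of (15) by $\Delta_j$, and sum over $j$ and $e$. The expectation of this sum is $O(\|\lambda\|_1\log n)=O(m\log n)$. By Markov's inequality, the sum is at most twice its expectation with probability at least $1/2$. Some outcome satisfies both this bound and (14), and for that outcome (c) holds. ∎
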